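\documentclass{article}
\usepackage[british]{babel}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{question}[proposition]{Question}
\numberwithin{equation}{proposition}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\supp}{\operatorname{supp}}
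\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\im}{\operatorname{Im}}

\title{Huygens' Principle for Hyperbolic Operators of Arbitrary Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve Hadamard's problem on the diffusion of waves for constant coefficient operators of arbitrary order in at most four variables, and for strictly hyperbolic ones in any number of variables. Among those which involve all the variables, only the wave operator in an even number $n\geq4$ of variables satisfies Huygens' principle, up to trivial transformations. For irreducible symbols this remains true in five variables, and fails in every dimension from six on. We also show that no strictly hyperbolic operator of order at least three with smooth coefficients satisfies Huygens' principle, and prove analogous results for symmetric systems.
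\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec_intro}

In his Yale lectures, Jacques Hadamard singled out the hyperbolic equations whose waves leave no wake behind them, and asked for a list of all such equations (\cite{Had23}). The model is the wave equation in an even number $n\geq 4$ of variables. The assertion that there is nothing else, up to trivial transformations, became known as Hadamard's conjecture. Most of the work on it concerns operators of second order with variable coefficients. The conjecture holds for a flat principal part in four variables (\cite{Mat39}), but fails in six variables (\cite{Ste53}) and for curved metrics (see \cite{Gun88}). The search for further counterexamples has led to root systems and integrable systems (see \cite{CFV99}).\\

For operators of higher order the problem is already non-trivial for constant coefficients, where it reads as follows. Let $x=(t,x')\in\RR\times\RR^{n-1}$, with dual variables $\zeta=(\tau,\xi)$. Let $P(\zeta)$ be a polynomial of degree $m$ whose principal part $p$ satisfies $p(1,0)=1$. (1) $P$ is \underline{hyperbolic} if the imaginary parts of the roots of $P(\cdot,\xi)$ are bounded for real $\xi$. The roots of $p(\cdot,\xi)$ are then real, and we list them as $\lambda_1(\xi)\leq\dots\leq\lambda_m(\xi)$. If they are distinct for all real $\xi\neq0$, then $p$ is \underline{strictly hyperbolic}. (2) $p$ is \underline{complete} if it cannot be written as a polynomial in fewer than $n$ linear forms. A complete hyperbolic quadratic form is a \underline{Lorentz form}. (3) If $P$ is hyperbolic, then $P(D)$ has a unique fundamental solution $E_P$ supported in $\{t\geq0\}$. It is analytic outside a cone of dimension less than $n$, the wave front. (4) $P$ satisfies \underline{Huygens' principle} if $E_P$ vanishes outside the wave front or, equivalently, if $\supp E_P$ is nowhere dense.\\

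The vanishing of $E_P$ on a component of the complement of the wave front is the subject of the theory of lacunas of Ivan Petrovsky (\cite{Pet45}) and of Michael Atiyah, Raoul Bott and Lars G\aa rding (\cite{ABG70}, \cite{ABG73}, see also \cite{Vas02}). Their topological criterion characterises the lacunas which persist under perturbation of the operator, or under passing to all its powers. Huygens' principle has neither kind of stability in general, and the criterion does not decide it when the complex hypersurface $\{p=0\}\subseteq\PP^{n-1}$ is singular. Singular hypersurfaces do give examples: the determinant of a Hermitian matrix (\cite{Gar47}), and other operators attached to homogeneous cones (\cite{VG67}). It remains to find out in which dimensions, and for which kinds of characteristics, such exceptions can occur.\\

Our main result answers this in the physical dimension without any hypothesis on the characteristics, and for strictly hyperbolic operators without any hypothesis on the dimension.

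\begin{theorem}\label{thm_main}
Let $P$ be a hyperbolic polynomial in $n\geq2$ variables whose principal part $p$ is complete. Assume one of the following:\\
(a) $p$ is strictly hyperbolic;\\
(b) $n\leq4$;\\
(c) $n=5$ and $p$ is irreducible.\\
Then $P$ satisfies Huygens' principle if and only if $n$ is even, $n\geq 4$, $p$ is a Lorentz form, and $P(\zeta)=p(\zeta+\beta)$ for some $\beta\in\CC^n$.
\end{theorem}

\begin{remark}
(1) The bound on the dimension is optimal. For all $n\geq6$ and $m\geq3$, there is an irreducible complete hyperbolic form of degree $m$ in $n$ variables which satisfies Huygens' principle (Example \ref{ex_six}).\\
(2) The other hypotheses only exclude degenerate examples. If $p$ is not complete, then $E_p$ is supported in a hyperplane. For $n=5$, the product of a Lorentz form in four variables with a power of the fifth variable satisfies Huygens' principle.\\
(3) We claim no novelty for $n\leq3$, or when the projective hypersurface $\{p=0\}$ is smooth over $\CC$, as these cases are within reach of the theory of lacunas. A strictly hyperbolic polynomial can have singularities at non-real points.
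\end{remark}

Case (a) is a consequence of the following statement, which allows arbitrary multiplicities.

\begin{theorem}\label{thm_crossing}
Let $P$ be a hyperbolic polynomial of degree $m$ in $n\geq2$ variables which satisfies Huygens' principle, and let $1\leq j<m$. Then $\lambda_j(\xi)=\lambda_{j+1}(\xi)$ for some real $\xi\neq0$, except possibly when $n$ is even and $j=m/2$.
\end{theorem}

We also treat variable coefficients. Here we only need an infinitesimal form of Huygens' principle at one point (Definition \ref{def_inf}), which is weaker than the classical one.

\begin{theorem}\label{thm_variable}
Let $L$ be a differential operator with smooth coefficients near $0\in\RR^n$, $n\geq3$, which satisfies the infinitesimal Huygens principle at $0$.\\
(1) If $L$ is scalar and strictly hyperbolic, then its order is at most $2$.\\
(2) Suppose $L$ is a symmetric system with principal symbol $\tau-A(\xi)$ at $0$, and that the eigenvalues of $A(\xi)$ have constant multiplicities for real $\xi\neq0$. Then $A$ is an orthogonal direct sum of blocks, each satisfying $(A(\xi)-b(\xi))^2=g(\xi)$ for a scalar linear form $b$ and a scalar quadratic form $g$ which is zero or positive definite. In other words, the symbol is a direct sum of transport and Dirac symbols.\\
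(3) Suppose $L$ is any symmetric system with principal symbol $\tau-A(\xi)$ at $0$, and $n\leq5$. If $\det(\tau-A(\xi))$ has a complete irreducible factor, then $n=4$ and this factor is a Lorentz form.
\end{theorem}

In §\ref{sec_special}, we specialise the fundamental solution to the tangent space at its pole and take the Fourier transform. This reduces all the statements to the study of homogeneous rational functions which are annihilated by an operator with constant coefficients. We call such functions thin.\\

In §\ref{sec_gap}, §\ref{sec_transport} and §\ref{sec_SS}, we find three obstructions to thinness. The first comes from a gap between the roots $\lambda_j$. The second is a transport equation along the fibres of the Gauss map, and rules out $n=3$ and $n=5$. The third comes from the singular support of an intersection complex, and settles $n=4$. The theorems are deduced in §\ref{sec_proofs}. Examples are given in §\ref{sec_examples}, and §\ref{sec_open} lists some problems which we leave open.

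\section*{Conventions}

We write $D=-i\partial$. A ``form'' is a homogeneous polynomial, and hyperbolic forms are normalised to be monic in $\tau$. The irreducible factors over $\CC$ of a hyperbolic form are hyperbolic, hence real, so irreducibility over $\RR$ and over $\CC$ agree. A hyperbolic form $p$ is complete if and only if $\partial_vp\neq0$ for every non-zero $v\in\RR^n$.\\

A ``strictly hyperbolic operator'' is a scalar operator of order $m$ with smooth coefficients, in which $D_t^m$ has coefficient $1$, and whose principal symbol is strictly hyperbolic at each point. A ``symmetric system'' is an operator $D_t-\sum_jA_j(x)D_{x'_j}+B(x)$ with smooth matrix coefficients and Hermitian $A_j$.\\

We denote by $\CD$ the sheaf of algebraic differential operators on $\CC^n$. For an irreducible closed subvariety $X\subseteq\CC^n$, we denote by $\CL(X)$ the simple regular holonomic $\CD$-module which corresponds to the intersection complex $IC_X$ with constant coefficients (\cite{HTT08}). The affine cone over a projective variety $Z$ is denoted by $\widehat Z$.

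\section{Specialisation and the Fourier transform}\label{sec_special}

This section turns Huygens' principle into an algebraic condition on the principal symbol. We begin by recalling what we need about fundamental solutions.

\begin{theorem}[{\cite{ABG70}, \cite[§12.5, §12.6]{Hor2}}]\label{thm_ABG}
Let $P$ be a hyperbolic polynomial with principal part $p$. Then:\\
(1) $P(D)$ has a unique fundamental solution $E_P$ supported in $\{t\geq0\}$, and for large $C$ the Fourier transform of $e^{-Ct}E_P$ is $1/P(\tau-iC,\xi)$;\\
(2) there is a closed semi-algebraic cone $W_p\subseteq\RR^n$ of dimension less than $n$, outside which $E_P$ is real analytic.
\end{theorem}

A strictly hyperbolic operator or a symmetric system defined near $0$ also has a fundamental solution with pole at $0$ and support in $\{t\geq0\}$, whose germ at $0$ is unique. We call it the forward fundamental solution.

\begin{definition}\label{def_inf}
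Let $L$ be (i) a hyperbolic operator $P(D)$, (ii) a strictly hyperbolic operator, or (iii) a symmetric system, and let $E$ be its forward fundamental solution. We say $L$ satisfies the \underline{infinitesimal Huygens principle} at $0$ if the tangent cone of $\supp E$ at $0$ has empty interior. Here the tangent cone is the set of limits of sequences $x_k/\epsilon_k$ with $x_k\in\supp E$ and $\epsilon_k\to0^+$.
\end{definition}

\begin{remark}\label{rmk_inf}
If $P$ satisfies Huygens' principle, then $\supp E_P\subseteq W_p$, so $P(D)$ satisfies the infinitesimal principle. For a strictly hyperbolic operator, the classical principle asks that $E$ be supported on the union of the rays issuing from $0$. This also implies the infinitesimal principle, because the tangent cone of that union consists of the rays of the principal part frozen at $0$.
\end{remark}

\begin{definition}
A homogeneous rational function $R$ on $\CC^n$ is \underline{thin} if $Q(\partial_\zeta)R=0$ for some non-zero form $Q$.
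\end{definition}

\begin{lemma}\label{lem_fourier}
Let $p$ be a hyperbolic form and $a$ any form. Then $a(D)E_p$ has nowhere dense support if and only if $a/p$ is thin.
\end{lemma}

\begin{proof}
The distribution $u=a(D)E_p$ is homogeneous, hence tempered and of finite order. By Theorem \ref{thm_ABG}.1, a form $Q$ satisfies $Q(\partial_\zeta)(a/p)=0$ if and only if $Q(x)u=0$. If this holds with $Q\neq0$, then $\supp u$ lies in the real zero set of $Q$, which is nowhere dense. Conversely, if $\supp u$ is nowhere dense, then $\supp u\subseteq W_p$ by Theorem \ref{thm_ABG}.2. Some non-zero form $q$ vanishes on $W_p$, and $q^Nu=0$ as soon as $N$ exceeds the order of $u$ (\cite[2.3.3]{Hor1}).
\end{proof}

\begin{proposition}\label{prop_special}
Let $L$ be as in Definition \ref{def_inf}, with principal symbol $\sigma(\zeta)$ at $0$. If $L$ satisfies the infinitesimal Huygens principle at $0$, then every entry of $\sigma^{-1}$ is thin.
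\end{proposition}

\begin{proof}
Write $L=\sum_{|\alpha|\leq m}a_\alpha(x)D^\alpha$. The distribution $E_\epsilon(x)=\epsilon^{n-m}E(\epsilon x)$ is the forward fundamental solution of $L_\epsilon=\sum\epsilon^{m-|\alpha|}a_\alpha(\epsilon x)D^\alpha$. We claim that $E_\epsilon$ converges, as $\epsilon\to0$, to the forward fundamental solution $E_0$ of $\sigma(D)$.\\

In case (i), the roots in $\tau$ of $P_\epsilon(\zeta)=\epsilon^mP(\zeta/\epsilon)$ have imaginary part $O(\epsilon)$, uniformly for real $\xi$. So $1/P_\epsilon(\tau-i,\xi)$ is uniformly bounded on $\RR^n$ for small $\epsilon$, and the claim follows from dominated convergence.\\

In cases (ii) and (iii), we may change the coefficients outside a small neighbourhood of $0$, as this does not affect the germ of $E$. We arrange that they are defined on $\RR^n$ and constant outside a compact set, and that $L$ is of the same type everywhere. For $0<\epsilon\leq1$, the coefficients of $L_\epsilon$ and each of their derivatives are then bounded uniformly in $\epsilon$. In case (ii), the characteristic roots are also uniformly separated on $|\xi|=1$. The constants in the energy estimates (\cite[§23.1, §23.2]{Hor3}) depend only on such bounds. For $t>0$, $E_\epsilon$ solves the Cauchy problem for $L_\epsilon$ with data $(0,\dots,0,i\delta)$, which do not depend on $\epsilon$. Hence the $E_\epsilon$ are bounded in $L^\infty([-T,T];H^{-n}(\RR^{n-1}))$ for each $T$. The coefficients of $L_\epsilon$ converge to those of $\sigma(D)$ in $C^\infty$ on compact sets, so every weak limit point of the $E_\epsilon$ is a fundamental solution of $\sigma(D)$ supported in $\{t\geq0\}$. It equals $E_0$ by uniqueness, and the claim is proved.\\

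A point outside the tangent cone of $\supp E$ has a neighbourhood which misses $\supp E_\epsilon$ for all small $\epsilon$. So $\supp E_0$ lies in the tangent cone, and is nowhere dense. As $E_0=\operatorname{adj}(\sigma)(D)E_{\det\sigma}$, we conclude by Lemma \ref{lem_fourier}.
\end{proof}

We record how thinness will be used in the next two sections.

\begin{lemma}\label{lem_contour}
Suppose $Q(\partial_\tau,\partial_\xi)R=0$. Let $\gamma$ be a closed contour in the $\tau$-plane which avoids the zeros of the denominator of $R(\cdot,\xi)$ for all $\xi$ in an open set $\Omega\subseteq\RR^{n-1}$. Then $\rho(s,\xi)=\frac1{2\pi i}\oint_\gamma e^{s\tau}R(\tau,\xi)\,d\tau$ satisfies $Q(-s,\partial_\xi)\rho=0$ on $\CC\times\Omega$.
\end{lemma}

\begin{proof}
Differentiate under the integral sign, and integrate by parts in $\tau$.
\end{proof}

\section{Gaps between the characteristic roots}\label{sec_gap}

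In this section we show that the waves on the two sides of a gap between the roots have to decouple. The use of moments below is close to Jan Boman's proof that a convex body whose tangent hyperplanes carry a Radon transform is an ellipsoid (\cite{Bom21}).\\

Let $p$ be a hyperbolic form of degree $m$ in $n\geq 2$ variables. We say $p$ has a \underline{gap} at $j$ if $\lambda_j(\xi)<\lambda_{j+1}(\xi)$ for all real $\xi\neq0$. Since $\lambda_i(-\xi)=-\lambda_{m+1-i}(\xi)$, there is a gap at $j$ if and only if there is one at $m-j$. Suppose there is a gap at $j$, with $1\leq j\leq m/2$. For real $\xi\neq0$, let $\gamma^-$ (resp. $\gamma^+$) be a positively oriented circle which encloses the $j$ smallest (resp. the $j$ largest) roots and no others. For a form $a$ and $R=a/p$, put
\[
\rho^\pm(s,\xi)=\frac1{2\pi i}\oint_{\gamma^\pm}e^{s\tau}R(\tau,\xi)\,d\tau=\sum_{k\geq0}r_k^\pm(\xi)\frac{s^k}{k!}.
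\]
The circles can be chosen locally constant in $\xi$, so the $r_k^\pm$ are smooth on $\RR^{n-1}-\{0\}$.

\begin{proposition}\label{prop_gap}
Assume $R$ is thin.\\
(1) If $n$ is even, then $r_k^++r_k^-$ is a polynomial for every $k$.\\
(2) If $n$ is odd, then $\rho^+=\rho^-=0$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem_contour}, $Q(-s,\partial_\xi)\rho^\pm=0$ for a non-zero form $Q$. After dividing by a power of $s$, this reads $\sum_{i\geq0}s^iQ_i(\partial_\xi)\rho^\pm=0$, where the $Q_i$ are forms and $Q_0\neq0$. The coefficient of $s^k$ expresses $Q_0(\partial)r_k^\pm$ as a linear combination of the $Q_i(\partial)r^\pm_{k-i}$ with $i\geq1$. By induction,
\[
Q_0(\partial)^{k+1}r_k^\pm=0.
\]
The functions $r_k^\pm$ are positively homogeneous of degree $e=\deg R+k+1$. The substitution $\tau\mapsto-\tau$ gives $r_k^\pm(-\xi)=(-1)^er_k^\mp(\xi)$. So $r=r_k^++(-1)^nr_k^-$ satisfies $r(-\xi)=(-1)^{e+n}r(\xi)$. By Lemma \ref{lem_liouville}, applied with $N=n-1$, it is a polynomial. This proves (1).\\

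If $n$ is odd, then $r$ is a homogeneous polynomial of degree $e$ and of parity opposite to $e$, so $r=0$. Thus $\rho^+=\rho^-$. For fixed $\xi$, these are exponential polynomials in $s$ with disjoint sets of exponents, so both vanish.
\end{proof}

The proof relied on the following Liouville property.

\begin{lemma}\label{lem_liouville}
Let $r$ be a smooth function on $\RR^N-\{0\}$ which is positively homogeneous of degree $e\in\ZZ$ and satisfies $r(-\xi)=(-1)^{e+N+1}r(\xi)$. If $Q(\partial)r=0$ for a non-zero form $Q$, then $r$ is a polynomial.
\end{lemma}

\begin{proof}
The function $r$ extends to a homogeneous distribution $\dot r$ on $\RR^N$ of the same degree and parity. For $e>-N$ this is because $r$ is locally integrable. For $e=-N-k$ with $k\geq0$ it is \cite[3.2.4]{Hor1}, since the parity of $r$ is opposite to that of $k$.\\

Let $d=\deg Q$. The distribution $Q(\partial)\dot r$ is supported at $0$ and homogeneous of degree $e-d$. It is thus a combination of the $\partial^\alpha\delta$ with $|\alpha|=d-e-N$, which have parity $(-1)^{d+e+N}$. But $Q(\partial)\dot r$ has the opposite parity, so it vanishes. Therefore the Fourier transform of $\dot r$ is supported in the real zero set of $Q$. It is also smooth outside the origin (\cite[7.1.18]{Hor1}). So it is supported at the origin, and $\dot r$ is a polynomial.
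\end{proof}

\begin{corollary}\label{cor_gap}
Let $p$ be a hyperbolic form of degree $m$ such that $1/p$ is thin. If $p$ has a gap at $j$, then $n$ is even and $j=m/2$.
\end{corollary}

\begin{proof}
We may assume $j\leq m/2$. Take $R=1/p$. It has poles inside $\gamma^+$ and $\gamma^-$, so $\rho^\pm\neq0$, and $n$ is even by Proposition \ref{prop_gap}.2. By Proposition \ref{prop_gap}.1, $r_k^++r_k^-$ is a polynomial which is homogeneous of degree $k+1-m$, so it vanishes for $k\leq m-2$. Hence, for fixed $\xi\neq0$, the function $\rho^++\rho^-$ vanishes to order at least $m-1$ at $s=0$. It is a non-zero solution of a linear ordinary differential equation of order $2j$ with constant coefficients, so its order of vanishing is at most $2j-1$. This gives $m\leq2j$.
\end{proof}

\section{The transport equation}\label{sec_transport}

We now study a thin function near one sheet of its polar locus. Throughout this section, $R$ is a thin rational function in $n\geq2$ variables, written in lowest terms, and $p$ is an irreducible hyperbolic form which divides its denominator.\\

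Let $\lambda(\xi)$ be the largest root of $p(\cdot,\xi)$. It is a convex function on $\RR^{n-1}$ (\cite{Gar59}), positively homogeneous of degree $1$. Choose a small connected open set $\Omega\subseteq\RR^{n-1}-\{0\}$ around a general point, such that:\\
(i) on $\Omega$, $\lambda$ is a simple root of $p$, and is not a root of the numerator of $R$ or of another irreducible factor of its denominator;\\
(ii) $\Hess\lambda$ has constant rank $r$ on $\Omega$, and $\nabla\lambda$ is a submersion of $\Omega$ onto an $r$-dimensional real analytic submanifold $Y\subseteq\RR^{n-1}$;\\
(iii) with $c=n-1-r$, there are real polynomials $f_1,\dots,f_c$ which vanish on $Y$, have independent differentials along $Y$, and generate the ideal of the Zariski closure of $Y$ in the local ring of $\CC^{n-1}$ at some point $y_0\in Y$.\\
Condition (iii) can be met because $\lambda$ is an algebraic function, so that the Zariski closure of $Y$ is an irreducible real variety of dimension $r$. The graph of $\lambda$ over any non-empty open subset of $\Omega$ is Zariski dense in $\{p=0\}$.\\

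For $y\in Y$ and $\eta\in\RR^c$, let $\II_{y,\eta}$ be the restriction of $\sum_i\eta_i\Hess f_i(y)$ to $T_yY$. Up to sign, it is the second fundamental form of $Y$ in the conormal direction $\sum_i\eta_i\nabla f_i(y)$.

\begin{lemma}\label{lem_coordinates}
(1) We have $c\geq1$, and the equations $y=\nabla\lambda(\xi)$, $\xi=\sum_i\eta_i\nabla f_i(y)$ define an open embedding $\xi\mapsto(y,\eta)$ of $\Omega$ into $Y\times\RR^c$. In these coordinates $\lambda=\xi\cdot y$, and $d\xi=J\,dy\,d\eta$, where $J$ is the product of $\det\II_{y,\eta}$ with a nowhere vanishing function of $y$.\\
(2) The form $\II_{y,\eta}$ is positive definite at the points of $\Omega$.\\
(3) If $p$ is complete, then no non-empty open subset of $Y$ lies in an affine hyperplane.
\end{lemma}

\begin{proof}
(1) Euler's identity gives $\lambda=\xi\cdot\nabla\lambda$ and $(\Hess\lambda)\xi=0$. As $T_yY$ is the image of $\Hess\lambda$, the vector $\xi$ is conormal to $Y$ at $y$. So $c\geq1$, and $\eta$ is well defined. The map $\xi\mapsto(y,\eta)$ has a smooth left inverse and both sides have dimension $n-1$, so it is an open embedding. The derivatives $\partial\xi/\partial\eta_i=\nabla f_i(y)$ form a basis of the conormal space. The derivative of $\xi$ along $v\in T_yY$ is $v'=\sum_i\eta_i(\Hess f_i)v$, and its restriction to $T_yY$ is $\II_{y,\eta}(v,\cdot)$. This gives the formula for $J$.\\

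(2) With $v\neq0$ and $v'$ as above, we have $(\Hess\lambda)v'=v$. So $\II_{y,\eta}(v,v)=v'\cdot(\Hess\lambda)v'$. This is positive, because $\Hess\lambda$ is positive semi-definite and does not annihilate $v'$.\\

(3) If $\nu\cdot\nabla\lambda=\kappa$ on an open set, with $\nu\neq0$ and $\kappa$ constant, then the constant vector field $w=(\kappa,\nu)$ is tangent to an open part of the graph of $\lambda$. So $p$ divides $\partial_wp$, which forces $\partial_wp=0$.
\end{proof}

\begin{proposition}[transport equation]\label{prop_transport}
For every $y$ in a dense open subset of $Y$, there are a non-zero homogeneous rational function $b_y(\eta)$ and a non-zero form $C_y$ such that
\[
C_y(\partial_\eta)\Big(b_y(\eta)\sqrt{\det\II_{y,\eta}}\Big)=0.
\]
\end{proposition}

\begin{proof}
Let $k+1$ be the order of the pole of $R$ along $\{p=0\}$. On $\Omega$ we have
\[
\rho(s,\xi):=\Res_{\tau=\lambda(\xi)}e^{s\tau}R(\tau,\xi)=e^{s\lambda}s^k\big(b(\xi)+O(s^{-1})\big).
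\]
Here and below, the error terms are polynomials in $s^{-1}$. By (i), $b$ is nowhere zero and is a homogeneous rational function of $(\lambda,\xi)$. For fixed $y$, both $\xi$ and $\lambda=\xi\cdot y$ are linear in $\eta$. So $b$ restricts to a non-zero homogeneous rational function $b_y(\eta)$.\\

Let $Q$ be a non-zero form with $Q(\partial)R=0$, and put $q(y)=Q(-1,y)\neq0$. By Lemma \ref{lem_contour}, $q(s^{-1}\partial_\xi)\rho=0$. Let $l\geq0$ be the largest integer such that $q\in(f_1,\dots,f_c)^l$ in the local ring at $y_0$. Then $gq=\sum_{|\alpha|=l}c_\alpha f^\alpha$ for some polynomials $g$ and $c_\alpha$, where the $c_\alpha$ do not all vanish identically on $Y$. Thus
\begin{equation}\label{eqn_transport}
\sum_{|\alpha|=l}c_\alpha(s^{-1}\partial_\xi)\,f(s^{-1}\partial_\xi)^\alpha\rho=0.
\end{equation}
For a polynomial $f$, let $X_f$ be the vector field $\nabla f(\nabla\lambda(\xi))\cdot\partial_\xi$. The Leibniz rule gives, for any smooth function $u$, the usual expansion of geometric optics:
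\[
e^{-s\lambda}f(s^{-1}\partial_\xi)(e^{s\lambda}u)=f(\nabla\lambda)u+s^{-1}\big(X_f+\tfrac12\dv X_f\big)u+O(s^{-2}).
\]
For $f=f_i$, the first term vanishes. By Lemma \ref{lem_coordinates}.1, we have $X_{f_i}=\partial_{\eta_i}$ and $\dv X_{f_i}=\partial_{\eta_i}\log J$. So the operator in the second term is $J^{-1/2}\partial_{\eta_i}J^{1/2}$. The coefficient of $e^{s\lambda}s^{k-l}$ in (\ref{eqn_transport}) now gives
\[
\sum_{|\alpha|=l}c_\alpha(y)\,\partial_\eta^\alpha(J^{1/2}b)=0.
\]
This is the assertion, for every $y$ at which some $c_\alpha$ is non-zero.
\end{proof}

\begin{proposition}\label{prop_ranks}
Assume $p$ is complete. Then:\\
(1) $r\geq1$, and $r\geq2$ if $n\geq4$;\\
(2) if $c=1$, then $n$ is even;\\
(3) $(r,c)\neq(2,2)$.\\
In particular, if $n\leq5$, then $n=4$ and $r=2$.
\end{proposition}

\begin{proof}
(1) A point lies in a hyperplane, so $r\geq1$ by Lemma \ref{lem_coordinates}.3. Suppose $r=1$ and $n\geq4$. By the same lemma, the curve $Y$ has a local analytic parametrisation $y(z)$ such that $y'(0)$, $y''(0)$, $y'''(0)$ are linearly independent. Extend it to a small complex disc. The pairs $(z,\xi)$ with $\xi\in\CC^{n-1}$ and $\xi\cdot y'(z)=0$ form a connected complex manifold. The holomorphic function $p(\xi\cdot y(z),\xi)$ vanishes on an open set of its real points, hence everywhere. So, for every $\xi$, each critical value of $z\mapsto\xi\cdot y(z)$ is a root of $p(\cdot,\xi)$.\\

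Choose real vectors $\xi_\epsilon$, depending affinely on $\epsilon$, such that
\[
\xi_\epsilon\cdot y(z)=\xi_\epsilon\cdot y(0)+\epsilon z+z^3/3+O(z^4).
\]
For small $\epsilon>0$, this function has a critical point $z=i\sqrt\epsilon+O(\epsilon)$. The critical value has imaginary part $\frac23\epsilon^{3/2}+O(\epsilon^2)\neq0$. This contradicts the hyperbolicity of $p$.\\

(2) If $c=1$, then $\det\II_{y,\eta}$ is a multiple of $\eta^{n-2}$, and $b_y$ is a multiple of an integer power of $\eta$. By Proposition \ref{prop_transport}, $b_y\sqrt{\det\II_{y,\eta}}$ is a polynomial. So $n-2$ is even.\\

(3) Suppose $r=c=2$, and let $y$ be as in Proposition \ref{prop_transport}. Then $\Delta(\eta)=\det\II_{y,\eta}$ is a non-zero binary quadratic form. We first show that it has a double root. Suppose not. For $v\in\CC^2-\{0\}$, the derivation $\partial_v$ preserves the set of homogeneous elements of $\sqrt\Delta\cdot\CC(\eta)$. It annihilates no non-zero element $h$ of this set: otherwise $h^2$ would be a multiple of a power of one linear form, whereas it has odd order along two distinct lines. As $C_y(\partial_\eta)$ is a constant times a product of such derivations, this contradicts Proposition \ref{prop_transport}.\\

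The pencil $\II_{y,\eta}$ contains a positive definite form, so it can be diagonalised simultaneously. As $\Delta$ has a double root, the two diagonal entries are proportional. So the linear map $\eta\mapsto\II_{y,\eta}$ has rank one. On an open subset of $Y$, we can therefore choose a frame $(\nu,\mu)$ of the conormal bundle such that $\II_\nu=0$ and $\II_\mu$ is definite. We conclude with the Codazzi equation. For a conormal field $\xi$ and tangent vectors $v,w$, we have $(\partial_v\xi)\cdot w=\II_\xi(v,w)$. So, in local coordinates on $Y$, the derivatives of $\nu$ are conormal: $\partial_i\nu=\theta_i\nu+\omega_i\mu$. Restricting $\partial_1\partial_2\nu=\partial_2\partial_1\nu$ to $TY$ gives
\[
\omega_2\,\II_\mu(\partial_1,\cdot)=\omega_1\,\II_\mu(\partial_2,\cdot),
\]
whence $\omega_1=\omega_2=0$. The line spanned by $\nu$ is thus constant, and an open subset of $Y$ lies in an affine hyperplane. This contradicts Lemma \ref{lem_coordinates}.3.\\

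The last assertion follows, since $r+c=n-1$ and $c\geq1$.
\end{proof}

\section{The singular support}\label{sec_SS}

In four variables the transport equation gives no restriction on a surface with non-degenerate second fundamental form, and we need a global argument. In this section, $R$ is a thin rational function on $\CC^4$. The module $\CD R$ is regular holonomic, being a submodule of a localisation of $\CO$.

\begin{lemma}\label{lem_SS}
Let $Z\subseteq\PP^3$ be an irreducible subvariety such that $\CL(\widehat Z)$ is a composition factor of $\CD R$.\\
(1) If $Z$ is a curve, then it is a line.\\
(2) If $Z$ is a surface, then the geometric genus of its general plane section equals the irregularity of a resolution of $Z$.
\end{lemma}

\begin{proof}
Let $Q$ be a non-zero form with $Q(\partial)R=0$. The characteristic variety of $\CD R$ lies in the zero set of the symbol of $Q(\partial)$. The same then holds for the characteristic variety of $\CL(\widehat Z)$, which is the singular support of $IC_{\widehat Z}$ (\cite[11.3.3]{KS90}). So, for a general linear form $\ell$, the graph of $d\ell$ does not meet this singular support, and the vanishing cycles $\phi_\ell(IC_{\widehat Z})$ are zero (\cite[§8.6]{KS90}). The stalk of $IC_{\widehat Z}$ at $0$ is therefore isomorphic to the stalk of its nearby cycles.\\

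We place intersection complexes in degrees $\geq0$, and compare Euler characteristics. By hard Lefschetz (\cite{BBD82}), the stalk at the vertex of the cone is the primitive part of $IH^*(Z)$. By homogeneity, the stalk of the nearby cycles is $IH^*(\widehat Z\cap\{\ell=1\})=IH^*(Z-H)$, where $H=\{\ell=0\}\subseteq\PP^3$. As $H$ is general, the latter has Euler characteristic $\chi(IH^*(Z))-\chi(IH^*(Z\cap H))$.\\

If $Z$ is a curve of geometric genus $g$, we get $1-2g=2-2g-\deg Z$, so $\deg Z=1$. If $Z$ is a surface, let $b_i=\dim IH^i(Z)$, and let $g$ be the geometric genus of $Z\cap H$. We get
\[
1-b_1+(b_2-1)=(2-2b_1+b_2)-(2-2g),
\]
so $b_1=2g$. A resolution $S\to Z$ is semi-small, and the summands other than $IC_Z$ in the decomposition theorem contribute only to $H^2(S)$. Hence $b_1=\dim H^1(S,\CC)$, which is twice the irregularity.
\end{proof}

\begin{lemma}\label{lem_factors}
(1) If an irreducible form $p$ divides the denominator of $R$, then $\CL(\{p=0\})$ is a composition factor of $\CD R$.\\
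(2) Let $R=1/p$, and let $p_1,p_2$ be distinct irreducible factors of $p$. Then $\{p_1=p_2=0\}\subseteq\PP^3$ is a union of lines.
\end{lemma}

\begin{proof}
(1) Let $U\subseteq\CC^4$ be the open set obtained by removing the singular locus of $X=\{p=0\}$ and the other components of the polar locus. On $U$, the module $\CO[1/p]/\CO$ is the simple module $\CL(X)|_U$, and $R$ has non-zero image in it. So some composition factor of $\CD R$ restricts to $\CL(X)|_U$. A simple module is determined by its restriction to $U$ when that restriction is non-zero.\\

(2) The module $\CD R$ contains $1/p_1p_2$. Consider its image in
\[
\CO[1/p_1p_2]\big/\big(\CO[1/p_1]+\CO[1/p_2]\big)=\mathcal H^2_{\{p_1=p_2=0\}}(\CO).
\]
Let $Z$ be a component of the projective curve $\{p_1=p_2=0\}$. Near the generic point of $\widehat Z$, this local cohomology module is $\CL(\widehat Z)$. The image of $1/p_1p_2$ is non-zero there, because $(p_1,p_2)$ is a regular sequence. As in (1), $\CL(\widehat Z)$ is a composition factor of $\CD R$, and Lemma \ref{lem_SS}.1 applies.
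\end{proof}

\begin{proposition}\label{prop_four}
Let $p$ be a complete irreducible hyperbolic form in four variables which divides the denominator of $R$. Then $p$ is a Lorentz form.
\end{proposition}

\begin{proof}
Let $V=\{p=0\}\subseteq\PP^3$. We must rule out $\deg V\geq3$, so assume this. By Lemmas \ref{lem_SS}.2 and \ref{lem_factors}.1, we can apply Lemma \ref{lem_surfaces} to $V$. There are two cases.\\

Case (i): exactly one line of $V$ passes through a general point. We use the notation of §\ref{sec_transport}. For a general $\xi\in\Omega$, the line through the real point $[\lambda(\xi):\xi]$ is unique, hence real. So $\lambda$ is linear on a real $2$-plane near $\xi$. As $\Hess\lambda(\xi)$ is a positive semi-definite form on $\RR^3$, it has rank at most $1$. But $r=2$ by Proposition \ref{prop_ranks}.\\

Case (ii): $\deg V=4$, and the normalisation $N$ of $V$ is isomorphic to $\PP^2$. The surface $N$ is defined over $\RR$ and has real points, so $N(\RR)$ is a real projective plane. The projection $[\tau:\xi]\mapsto[\xi]$ induces a finite real morphism $\pi:N\to\PP^2$ of degree $4$. Over a real point outside the discriminant of $p$, the fibre of $\pi$ consists of four real points. Since $\pi$ is open, every point over a real point is a limit of such points, and is therefore real. A theorem of Kummer and Shamovich (\cite[2.19]{KuS20}) says that a finite surjective morphism of smooth real varieties, under which real points have only real preimages, is unramified at the real points. So $\pi$ induces a four-sheeted covering $\PP^2(\RR)\to\PP^2(\RR)$, which does not exist.
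\end{proof}

The lemma invoked above is classical, and goes back to del Pezzo and Picard in the case of genus zero. We include a proof because $V$ may have arbitrary singularities.

\begin{lemma}\label{lem_surfaces}
Let $V\subseteq\PP^3$ be an irreducible surface of degree $d\geq3$, and $S\to V$ a resolution. Assume that the geometric genus $g$ of a general plane section equals $q=h^1(S,\CO_S)$. Then either exactly one line of $V$ passes through a general point of $V$, or $d=4$ and the normalisation of $V$ is $\PP^2$.
\end{lemma}

\begin{proof}
Let $M$ be the pullback of $\CO(1)$ to $S$, and $C$ the pullback of a general plane. It is a smooth connected curve of genus $g$. A line of $V$ through a general point lifts to a rational curve of $M$-degree $1$ on $S$.\\

Suppose $q=0$. Then $C\cong\PP^1$, and the sequence $0\to\CO_S\to M\to M|_C\to0$ gives $h^0(M)=d+2$. So $|M|$ maps $S$ birationally onto a surface $S'$ of degree $d$ in $\PP^{d+1}$, and $V$ is a finite birational projection of $S'$. By del Pezzo's theorem (\cite{EH87}), $S'$ is the Veronese surface or a rational normal scroll, possibly a cone. The first case is the second alternative of the lemma. A rational normal scroll of degree at least $3$ contains exactly one line through its general point, so the second case gives the first alternative.\\

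Suppose $q>0$. The map $H_1(C,\ZZ)\to H_1(S,\ZZ)$ is surjective (\cite[1.1]{FL81}). As $g=q$, the Jacobian of $C$ maps isomorphically onto the Albanese variety of $S$, so the Albanese map embeds $C$. The bundle $M$ is nef and big, so $H^1(S,K_S+M)=0$, and adjunction gives
\[
h^0(K_S+M)=h^0(K_S)+g-q=h^0(K_S).
\]
If $h^0(K_S)$ were positive, we would have $h^0(K_S+M)\geq h^0(K_S)+h^0(M)-1>h^0(K_S)$. So $h^0(K_S)=0$, and the image of the Albanese map is a curve. We obtain a fibration $S\to C$ of which $C$ is a section. Its general fibre is smooth and connected of $M$-degree $1$, hence maps onto a line. Every rational curve on $S$ lies in a fibre, because $g>0$. So exactly one line passes through a general point of $V$.
\end{proof}

\section{Proofs of the theorems}\label{sec_proofs}

We now combine the three obstructions. By Remark \ref{rmk_inf} and Proposition \ref{prop_special}, if $P$ satisfies Huygens' principle, then $1/p$ is thin. So Theorem \ref{thm_crossing} follows at once from Corollary \ref{cor_gap}.

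\begin{proof}[Proof of Theorem \ref{thm_main}]
\underline{Step 1}. We recall the classical case in which $p$ is a Lorentz form.\\

Completing the square gives $P(\zeta)=p(\zeta+\beta)+\kappa$ with $\kappa\in\CC$. The shift by $\beta$ multiplies the fundamental solution by an exponential, so we may assume $\beta=0$. Then $E_P=\sum_{k\geq1}(-\kappa)^{k-1}E_{p^k}$. Inside the light cone, $E_{p^k}$ is a constant multiple of the $(k-n/2)$-th power of the dual Lorentz form, and the constant vanishes exactly when $n$ is even and $k<n/2$ (\cite{Rie49}). The terms of the series have distinct degrees of homogeneity. So $E_P$ vanishes inside the cone if and only if $\kappa=0$, $n$ is even and $n\geq4$.\\

It remains to show that $p$ is a Lorentz form whenever $P$ satisfies Huygens' principle. We know that $1/p$ is thin, and $m\geq2$ because $p$ is complete.\\

\underline{Step 2}. Cases (a) and (c).\\

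In case (a) there is a gap at $j=1$, so $m=2$ by Corollary \ref{cor_gap}. Case (c) cannot occur, by Proposition \ref{prop_ranks}.\\

\underline{Step 3}. In case (b), every irreducible factor of $p$ is linear, or is a Lorentz form in four variables.\\

For $n\leq3$, an irreducible factor which is not linear would be complete, and this is excluded by Proposition \ref{prop_ranks}. Let $n=4$. By Proposition \ref{prop_four}, we only need to exclude factors which define a cone over an irreducible plane curve of degree at least $2$. Suppose there are such factors, and let $p_1$ be one of largest degree. Choose linear coordinates $(z,w)\in\RR\times\RR^3$ such that $p_1$ depends only on $w$. Every line on the cone $\{p_1=0\}$ passes through its vertex.\\

Let $p_2$ be another irreducible factor. Its degree $d$ is at most $\deg p_1$. Write $p_2=\sum_{i=0}^dz^{d-i}g_i(w)$, where $g_i$ is a form of degree $i$. By Lemma \ref{lem_factors}.2, $\{p_1=p_2=0\}$ consists of finitely many lines through the vertex. So, for a general complex $w$ with $p_1(w)=0$, the polynomial $z\mapsto p_2(z,w)$ has no root, and is thus constant. It follows that $p_1$ divides $g_i$ for all $i<d$, and hence that $g_i=0$ for $i<d$. So every factor of $p$ is independent of $z$, which contradicts completeness.\\

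\underline{Step 4}. We finish case (b).\\

Up to a constant factor, the fundamental solution of a linear form is a positive measure on a ray, and that of a Lorentz form in four variables is a positive measure on the boundary of the forward light cone. By Step 3, $E_p$ is a constant multiple of a convolution of such measures, and $\supp E_p$ is the sum of their supports. This sum is nowhere dense by Lemma \ref{lem_fourier}. If all the factors were linear, the rays would span $\RR^n$ by completeness, and the sum would have interior points. So there is a Lorentz factor. The sum of the boundary of a light cone and a ray has interior points, since the ray is transversal to the cone somewhere. So there is no further factor, and $p$ is a Lorentz form.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_variable}]
(1) This follows from Proposition \ref{prop_special} and Corollary \ref{cor_gap}.\\

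(2) We argue by induction on the size $m$ of the matrices. If $A(\xi)$ has only one eigenvalue, then it is scalar, and we take $g=0$. Otherwise, let $j$ be the multiplicity of the smallest eigenvalue. As $A(-\xi)=-A(\xi)$, it is also the multiplicity of the largest one. So $p=\det(\tau-A(\xi))$ has a gap at $j\leq m/2$.\\

By Proposition \ref{prop_special}, we may apply Proposition \ref{prop_gap} to each entry of $(\tau-A(\xi))^{-1}$. The matrices $r_0^\pm(\xi)$ are the orthogonal projections onto the two extreme eigenspaces. They are non-zero, so $n$ is even. Hence $r_0^++r_0^-$ is a polynomial of degree $0$, that is, a constant orthogonal projection. It commutes with every $A(\xi)$. On its image, $A(\xi)$ has two distinct eigenvalues $\lambda^\pm(\xi)$ of equal multiplicity. So $b=(\lambda^++\lambda^-)/2$ is linear, being a multiple of the trace, and $(A(\xi)-b(\xi))^2$ is the scalar $g=(\lambda^+-\lambda^-)^2/4$. This shows that $g$ is a positive definite quadratic form. The induction hypothesis applies to the orthogonal complement.\\

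(3) Every irreducible factor of $\det(\tau-A(\xi))$ divides the denominator of some entry of $(\tau-A(\xi))^{-1}$, since the determinant of this inverse has a pole along it. The entries are thin by Proposition \ref{prop_special}. We conclude by Propositions \ref{prop_ranks} and \ref{prop_four}.
\end{proof}

\section{Examples}\label{sec_examples}

Our first example shows that Theorem \ref{thm_main} does not extend to irreducible symbols in six or more variables.

\begin{example}\label{ex_six}
Let $n\geq6$ and $m\geq3$. Take coordinates $a,b,c\in\RR$, $u\in\RR^2$ and $v\in\RR^{n-5}$, and put $c_k=c+kv_1$ for $1\leq k\leq m-2$. Then
\[
p=b\,c_1\cdots c_{m-2}\Big(a-\frac{u\cdot u}{b}-\sum_{k=1}^{m-2}\frac{v\cdot v}{c_k}\Big)
\]
is an irreducible complete form of degree $m$. It is hyperbolic when the $\tau$-axis is spanned by $e=(1,1,1,0,0)$, and it satisfies Huygens' principle.
\end{example}

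\begin{proof}
We have $p(e)=1$. Add $\tau e$ with $\im\tau>0$ to a real point. Then $b$ and the $c_k$ lie in the upper half-plane, and the bracket has imaginary part at least $\im\tau$. So $p\neq0$ there. As $p$ is real, it is hyperbolic.\\

Write $p=aF-G$ with $F=b\,c_1\cdots c_{m-2}$, where $G$ does not involve $a$. None of the linear factors of $F$ divides $G$, so $p$ is irreducible. Suppose $\partial_wp=0$. The coefficient of $a$ gives $\partial_wF=0$, so $\partial_w$ annihilates $b$ and every $c_k$. Differentiating the bracket then gives $w_a-2(u\cdot w_u)/b-2(v\cdot w_v)\sum_k1/c_k=0$. So $w_a$, $w_u$ and $w_v$ vanish, and then $w=0$. Hence $p$ is complete.\\

Finally, let $Q(\partial)=4\partial_a\partial_b-\partial_{u_1}^2-\partial_{u_2}^2$. A direct computation gives $Q(\partial)(ab-u\cdot u)^s=4s(s+1)(ab-u\cdot u)^{s-1}$, which vanishes for $s=-1$. For fixed $(c,v)$, the function $1/p$ is a constant multiple of a translate of $(ab-u\cdot u)^{-1}$ in the variable $a$. So $Q(\partial)(1/p)=0$, and Lemma \ref{lem_fourier} applies.
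\end{proof}

\begin{remark}
For $n=6$ and $m=3$, this form is the determinant of the Hermitian matrix
\[
\begin{pmatrix}a&u_1+iu_2&v\\u_1-iu_2&b&0\\v&0&c\end{pmatrix},
\]
so it is a linear section of G\aa rding's example in \cite{Gar47}. The corresponding symmetric system also has a fundamental solution with nowhere dense support. Thus Theorem \ref{thm_variable}.3 fails for $n=6$.
\end{remark}

Since §\ref{sec_transport} and §\ref{sec_SS} apply to arbitrary thin functions, one can also treat systems with static modes, for which Huygens' principle can only hold after a time derivative.

\begin{example}
Consider Maxwell's equations $M\partial_t(\mathbf E,\mathbf H)=(\operatorname{curl}\mathbf H,-\operatorname{curl}\mathbf E)$ in $\RR^3$, where $M$ is any constant real symmetric positive definite $6\times6$ matrix. The characteristic polynomial is $\tau^2F(\tau,\xi)$, where $F$ is the Fresnel quartic. If the time derivative of the forward fundamental solution has nowhere dense support, then $F$ is a product of two Lorentz forms.
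\end{example}

\begin{proof}
After a constant change of unknowns, the system is $D_t-A(D_{x'})$. For real $\xi\neq0$, the Hermitian matrix $A(\xi)$ has two positive, two zero and two negative eigenvalues. By Lemma \ref{lem_fourier}, the entries of $\tau(\tau-A(\xi))^{-1}$ are thin. Every irreducible factor $p$ of $F$ divides the denominator of one of them.\\

For real $\xi\neq0$, no root of $p(\cdot,\xi)$ is zero. So the number of positive roots does not depend on $\xi$, and replacing $\xi$ by $-\xi$ shows that it equals the number of negative roots. If $p$ were constant along a real direction $(\tau_0,\xi_0)$, then $\xi_0\neq0$ and all the roots of $p(\cdot,\xi_0)$ would equal $\tau_0$. So $p$ is complete, and Proposition \ref{prop_four} applies.
\end{proof}

\section{Questions}\label{sec_open}

\begin{question}[Reducible symbols in five variables]
Let $p$ be a complete hyperbolic form in five variables which satisfies Huygens' principle. By Proposition \ref{prop_ranks}, none of its irreducible factors is complete. Is $p$, in suitable coordinates, the product of a Lorentz form in four variables with a power of the fifth?
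\end{question}

\begin{question}[Six variables]
Let $p$ be an irreducible complete hyperbolic form of degree at least $3$ in six variables which satisfies Huygens' principle. Is $p$ the determinant of a Hermitian matrix of linear forms? Propositions \ref{prop_transport} and \ref{prop_ranks} restrict the case of a degenerate Gauss map. In the non-degenerate case, one would need an analogue of Lemma \ref{lem_surfaces} for singular fourfolds.
\end{question}

\begin{question}[Systems in four variables]
Theorem \ref{thm_variable}.3 determines the complete factors of the characteristic polynomial of a symmetric system in four variables which satisfies Huygens' principle. Which systems with such a characteristic polynomial do satisfy the principle, when the multiplicities are not constant?
\end{question}

\end{document}
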